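\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,url,amsmath,amssymb,amsthm}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\ip}[2]{\langle #1 \vert #2 \rangle}
\newcommand{\op}[1]{\operatorname{#1}}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{topic}[theorem]{}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Ball packings from finite planes]{Ball packings of superpolynomial chromatic number from finite planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Starting from the lines of a finite affine plane, we build an integral Lorentzian lattice
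spanned by a very large set of vectors that have equal negative norm and nonnegative mutual
inner products. These vectors determine a packing of equal balls, in which two balls touch
exactly when the vectors are orthogonal.
\par
A rank computation in characteristic $2$ shows that every set of pairwise non-touching balls
in this packing is small. We obtain finite packings of equal balls in $\RR^d$ whose contact
graphs have independence ratio at most $\exp(-d^{1/3-o(1)})$. So the chromatic number of ball
packings is not bounded by any polynomial in the dimension. It also follows that a question
of Erd\H{o}s on minimum distances has a negative answer, even if the linear function in it is
replaced by an arbitrary polynomial. The centers of the balls are the words of a binary linear code.
\end{abstract}
\maketitle

\section{Introduction}

\begin{topic}{\bf The results:}
\label{intro}
Let $Y$ be a finite subset of $\RR^d$ with at least two points. Its {\it contact graph} has vertex
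set $Y$, and two points are adjacent if they realize the minimum distance of $Y$.
This is the tangency graph of a packing of equal balls centered at the points of $Y$.
Let $\chi(d)$ be the largest chromatic number of a contact graph in $\RR^d$.
Let $\rho(d)$ be the largest real number such that every contact graph in $\RR^d$
has an independent set containing at least a fraction $\rho(d)$ of its vertices.
The regular simplex and the volume bound on the kissing number give
\begin{equation*}
d+1 \leq \rho(d)^{-1} \leq \chi(d) \leq 3^d.
\end{equation*}
Erd\H{o}s asked whether $\rho(d) \geq c/d$ for an absolute constant $c>0$
(\cite{Er}; see the remarks to problem 1066 in \cite{Bl}).
The growth of $\chi(d)$, for equal or unequal balls, is a higher dimensional form of the map
coloring problem (see \cite{Ma}, \cite{BD}, \cite{Ch} and the survey \cite{Sw2}).
The earlier lower bounds known to me are polynomial in $d$, and the upper bounds are exponential.
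\par
We prove that no polynomial upper bound holds. More precisely,
{\it for every $\epsilon>0$ and all sufficiently large $d$,}
\begin{equation}
\chi(d) \geq \rho(d)^{-1} \geq \exp\bigl(d^{1/3-\epsilon}\bigr).
\label{eq-main}
\end{equation}
The sets $Y$ that we use are binary linear codes. Thus there is a linear code of length $d$
in which every subset with larger minimum distance, linear or not, contains at most
a fraction $\exp(-d^{1/3-\epsilon})$ of the words. Consequently \eqref{eq-main} also holds when
distances are measured in the $\ell_p$ norm, for any $1 \leq p < \infty$ (see \ref{c-main}).
We do not determine whether $\chi(d)$ is exponential in $d$.
\end{topic}

\begin{topic}{\bf Examples:}
\label{examples}
\begin{enumerate}
\item In the plane one knows that $8/31 \leq \rho(2) \leq 5/16$, by Swanepoel \cite{Sw1} and
Pach and T\'oth \cite{PT}.
\item Let $q$ be a prime power. Using generalized quadrangles, Chen \cite{Ch} found packings of equal
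balls in dimension $q^3-q^2+q$ with chromatic number $q^3+1$. This lower bound, of size $(1+o(1))d$,
is the best one for large $d$ that I know to have been published.
\item A better bound follows at once from de Caen's equiangular lines \cite{dC}.
For $d = 3\cdot 2^{2t-1}-1$ there are $\tfrac{2}{9}(d+1)^2$ unit vectors in $\RR^d$ with
inner products $\pm (2^t+1)^{-1}$. In an independent set all these inner products are negative,
so it has at most $2^t+2$ elements. Hence $\rho(d)^{-1} \geq c\, d^{3/2}$.
This already answers the question of Erd\H{o}s in its literal form.
The point of \eqref{eq-main} is that it excludes every power of $d$.
\item Contact graphs of very large degree were constructed by Alon \cite{Al} and by
Ashikhmin, Barg and Vl\u{a}du\c{t} \cite{ABV}. Large degree does not force large chromatic number.
For instance, a word of minimum weight in a Reed--Solomon code over $\FF_q$ is a polynomial
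of the largest permitted degree. So the top coefficient colors the minimum distance graph of this code with $q$ colors.
\end{enumerate}
\end{topic}

\begin{topic}{\bf Remarks on the construction:}
\begin{itemize}
\item Our argument has some resemblance to Basak's construction of modular lattices \cite{Ba}.
He prescribes inner products by the incidence relation of $\PP^2(\FF_q)$, finds that the form
has a large radical and a Lorentzian quotient, and then deduces his main theorem from the
rank of the incidence matrix in the characteristic of the plane \cite{GM}.
We too use a finite plane in characteristic $0$ to get small rank and Lorentzian signature
(see \ref{p-lattice}), and we finish by a rank computation in the characteristic of the plane
(see \ref{th-main}). Our generators are polynomials with values in the plane, rather than its points
and lines, and our lattices are defined over $\ZZ$.
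\item The coloring in \ref{examples}(4) exists because the shortest words have as many zeros as possible.
We arrange for the shortest words to have an {\it intermediate} number of zeros.
This is done by applying a cubic polynomial with a local maximum to a Gram matrix.
Kahn and Kalai \cite{KK} used a quadratic polynomial with a minimum in a similar way for diameter graphs.
\item To preserve positive semidefiniteness, the cubic should have nonnegative coefficients.
Its local maximum then lies at a negative number $-b$, and the cubic returns to the same height at $b/2$.
So we need a set of vectors in which the inner product $-b$ is common, while all inner products of distinct vectors are
less than $b/2$. The finite plane supplies this asymmetry (see \ref{l-kappa}, \ref{l-beta}).
\item Making the words of a special multiplicative shape the lightest words of a code is an idea of
Austrin and Khot \cite{AK}. The rank bound that we use is due to Croot, Lev and Pach \cite{CLP},
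and we apply it to a power map as Green did in \cite{Gr}. The use of a binomial coefficient modulo $2$
to isolate one number of zeros goes back to Frankl and Wilson \cite{FW}.
\end{itemize}
\end{topic}

\begin{topic}{\bf Plan:}
Section \ref{s-lattice} constructs the Lorentzian lattice.
Section \ref{s-packing} passes to the packing and bounds its independent sets.
Section \ref{s-poly} collects the facts about polynomials over finite fields that are needed on the way,
with short proofs.
\end{topic}

\section{Lorentzian lattices from polynomials with values in a finite plane}
\label{s-lattice}

\begin{topic}{\bf Parameters:}
\label{param}
Fix an integer $v \geq 6$. Let $r = 2^j$, where $j$ is odd. {\it Throughout, $r$ is assumed to be
sufficiently large in terms of $v$.} Put
\begin{equation*}
q = r^{10}, \qquad Q = q^2 = r^{20}, \qquad M = r^{v-2}, \qquad n = r^{v+12}-1,
\end{equation*}
and let $F = \FF_Q$. Since $q = 4^{5j}$ and $5j$ is odd, $5$ divides $q+1$.
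Note also that $M$ is a power of $2$ and that $n \equiv -1 \bmod M$.
Let $m(a) = \binom{a+v}{v}$. This is the dimension of the space of polynomials of total degree at most $a$
in the variables $X = (X_1, \dotsc, X_v)$. We have $m(5r) \leq (6r)^v$.
\end{topic}

\begin{definition}
\label{def-V}
For $e \geq 1$, let $V_e$ be the $F$-vector space of binary forms
\begin{equation*}
g(X;s,t) = \sum_{a=0}^{e} g_a(X)\, s^{e-a} t^a, \qquad g_a \in F[X], \quad \deg g_a \leq er.
\end{equation*}
We write $V = V_5$. If $f \in V_1$, then $f^5 \in V$.
Given points $x_1, \dotsc, x_n \in F^v$, not necessarily distinct, and $g \in V_e$, let
\begin{equation*}
w(g) = \# \lbrace i \colon g_0(x_i) = \dotsb = g_e(x_i) = 0 \rbrace.
\end{equation*}
In particular $w(0) = n$.
\end{definition}

\begin{proposition}
\label{p-points}
There exist points $x_1, \dotsc, x_n \in F^v$ and an $F$-subspace $W \subseteq V_1$ of dimension $9M/4$ such that
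\par
(a) $w(g) < r^{v+1}$ for all nonzero $g \in V$;
\par
(b) $w(f) \leq 2M-2$ for all nonzero $f \in W$.
\end{proposition}

A random choice works; the proof is in section \ref{s-poly}. From now on these points and the subspace $W$ are fixed.

\begin{definition}
View $F$ as an affine plane over $\FF_q$. Its $q+1$ lines through $0$ are the elements of the cyclic group
$F^*/\FF_q^*$. Call such a line {\it ordinary} if it is not a fifth power in this group.
The number of ordinary lines is
\begin{equation*}
u = 4(q+1)/5.
\end{equation*}
For each ordinary line $l$, take the $q-1$ nontrivial characters of the additive group $F/l$,
and regard them as characters of $F$. Let $\kappa \colon F \to \ZZ$ be the sum of these $u(q-1)$ characters.
Since $q$ is even, each of them takes values in $\lbrace \pm 1 \rbrace$.
\end{definition}

\begin{lemma}
\label{l-kappa}
One has $\kappa(0) = qu-u$. If $a \neq 0$, then $\kappa(a) < u/4$ and $\kappa(a^5) = -u$.
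\end{lemma}
\begin{proof}
An ordinary line $l$ contributes $q-1$ to $\kappa(a)$ if $a \in l$, and contributes $-1$ otherwise. So
\begin{equation*}
\kappa(a) = q \cdot \# \lbrace \text{ordinary lines containing } a \rbrace - u.
\end{equation*}
The point $0$ lies on all $u$ ordinary lines. A nonzero point $a$ is joined to $0$ by just one line, so
$\kappa(a) \leq q-u = (q-4)/5 < u/4$. The line joining $0$ to $a^5$ is not ordinary.
\end{proof}

\begin{definition}
\label{def-beta}
Choose a representative $(s,t) \in F^2$ for each of the $Q+1$ points of $\PP^1(F)$.
Let $T$ be the set of triples $z = (i,s,t)$, where $1 \leq i \leq n$ and $(s,t)$ is one of these representatives.
So $\abs{T} = n(Q+1)$. For $g \in V_e$, write $g(z) = g(x_i;s,t)$, and let $Z(g)$ be the number of $z \in T$ with $g(z) = 0$.
Define
\begin{equation*}
\beta(g) = \sum_{z \in T} \kappa(g(z)) \quad \text{for } g \in V,
\qquad \text{and} \qquad
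b = u\abs{T} - qu\bigl(n + Q(M-1)\bigr).
\end{equation*}
The function $\beta$ is a sum of
\begin{equation*}
D = u(q-1)\abs{T}
\end{equation*}
characters of the additive group $V$. Since $u \leq q$, we have $D \leq nQ^2 \leq r^{v+52}$.
\end{definition}

\begin{lemma}
\label{l-beta}
(a) The integer $b$ satisfies $\tfrac{9}{10} u \abs{T} \leq b \leq D$.
\par
(b) If $g \in V$ is nonzero, then $2\beta(g) < b$.
\par
(c) If $f \in V_1$ and $w(f) = M-1$, then $\beta(f^5) = -b$.
\end{lemma}
\begin{proof}
(a) Clearly $b \leq u\abs{T} \leq D$. For the lower bound, note that
\begin{equation*}
\frac{q(n+Q(M-1))}{\abs{T}} \leq \frac{1}{q} + \frac{qM}{n} \leq \frac{1}{10}.
\end{equation*}
\par
(b) A nonzero binary quintic has at most $5$ zeros on $\PP^1(F)$. So \ref{p-points}(a) gives
$Z(g) \leq 5n + (Q+1)r^{v+1}$, and hence
\begin{equation*}
\frac{qZ(g)}{\abs{T}} \leq \frac{5}{q} + \frac{r^{v+11}}{n} \leq \frac{1}{10}.
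\end{equation*}
By lemma \ref{l-kappa}, we get
$\beta(g) \leq \tfrac{1}{4}u\abs{T} + quZ(g) \leq \tfrac{7}{20} u \abs{T}$. Now use (a).
\par
(c) For each $i$, the linear form $f(x_i;s,t)$ vanishes at exactly one point of $\PP^1(F)$,
unless it is the zero form, in which case it vanishes at all $Q+1$ points.
So $Z(f) = n + Qw(f)$. Lemma \ref{l-kappa} gives $\beta(f^5) = quZ(f) - u\abs{T}$,
and this equals $-b$ when $w(f) = M-1$.
\end{proof}

\begin{definition}
\label{def-L}
Let $L^{\circ}$ be the free abelian group with basis $\lbrace [g] \colon g \in V \rbrace$.
Give it the symmetric bilinear form
\begin{equation}
\ip{[g]}{[h]} = \bigl(\beta(g-h)+b\bigr)^2 \bigl(b - 2\beta(g-h)\bigr).
\label{eq-form}
\end{equation}
Let $L = L^{\circ}/\op{Rad}(L^{\circ})$, where the radical $\op{Rad}(L^{\circ})$ consists of the vectors orthogonal to
all of $L^{\circ}$. We call a lattice {\it Lorentzian} if its Gram matrix has exactly one positive eigenvalue. Put
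\begin{equation*}
d_0 = 2D^3 + 3bD^2 \qquad \text{and} \qquad \delta = (d_0 - b^3)/2.
\end{equation*}
Since $0 < b \leq D \leq r^{v+52}$, we have
\begin{equation}
\delta > 0 \qquad \text{and} \qquad d_0 \leq 5D^3 \leq r^{3v+157}.
\label{eq-dim}
\end{equation}
\end{definition}

\begin{topic}{\bf Sign coordinates on $L$:}
\label{t-sign}
We use the identity
\begin{equation*}
(\beta+b)^2(b-2\beta) = b^3 - (2\beta^3 + 3b\beta^2).
\end{equation*}
A product of characters is a character, and $b$ is a positive integer. So the function
$2\beta^3 + 3b\beta^2$ expands as a sum of exactly $d_0$ characters
$\theta_1, \dotsc, \theta_{d_0} \colon V \to \lbrace \pm 1 \rbrace$, with repetitions allowed. Therefore
\begin{equation}
\ip{[g]}{[h]} = b^3 - \sum_{i=1}^{d_0} \theta_i(g)\theta_i(h).
\label{eq-sign}
\end{equation}
We call $(1;\theta_1(g), \dotsc, \theta_{d_0}(g))$ the {\it sign coordinates} of $[g]$.
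\end{topic}

\begin{proposition}
\label{p-lattice}
(a) Each vector $[g]$ has norm $-2\delta$.
\par
(b) If $g \neq h$, then $\ip{[g]}{[h]} \geq 0$, with equality if and only if $\beta(g-h) = -b$.
In particular, $[g]$ and $[h]$ are orthogonal if $g-h = f^5$ for some $f \in W$ with $w(f) = M-1$.
\par
(c) The lattice $L$ is Lorentzian and has rank at most $d_0+1$.
\end{proposition}
\begin{proof}
Part (a) follows from \eqref{eq-sign}. Part (b) follows from \eqref{eq-form} and lemma \ref{l-beta}.
\par
By \eqref{eq-sign}, the form on $L^{\circ}$ is pulled back from the form
$b^3y_0^2 - y_1^2 - \dotsb - y_{d_0}^2$. So $L$ has rank at most $d_0+1$ and at most one positive eigenvalue.
Suppose it has none. After changing the sign of the form, the $[g]$ become nonzero vectors with pairwise
nonpositive inner products in a Euclidean space of dimension at most $d_0+1$.
There can be at most $2(d_0+1)$ such vectors. This contradicts \eqref{eq-dim}, since $\abs{V} \geq 2^r$.
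\end{proof}

\section{Packings of equal balls with small independent sets}
\label{s-packing}

\begin{topic}{\bf The binary code attached to $L$:}
\label{t-code}
Write $\theta_i(g) = (-1)^{c_i(g)}$ with $c_i(g) \in \FF_2$. Then
$c = (c_1, \dotsc, c_{d_0})$ is an $\FF_2$-linear map from $V$ to $\FF_2^{d_0}$. Let $C$ be its image.
By \eqref{eq-sign}, the Hamming distance between two words of $C$ is
\begin{equation}
\op{dist}(c(g),c(h)) = \frac{1}{2}\Bigl(d_0 - \sum_{i} \theta_i(g)\theta_i(h)\Bigr)
= \delta + \frac{1}{2}\ip{[g]}{[h]}.
\label{eq-dist}
\end{equation}
If $g \neq h$, this is at least $\delta > 0$ by \ref{p-lattice}(b). So $c$ is injective,
and two words of $C$ are at distance $\delta$ exactly when the corresponding vectors of $L$ are orthogonal.
\end{topic}

\begin{theorem}
\label{th-main}
Let $A \subseteq C$ be a set in which no two words are at distance $\delta$. Then
\begin{equation*}
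\abs{A} \leq \exp(-r^{v-5})\, \abs{C}.
\end{equation*}
In particular, the minimum distance of $C$ is equal to $\delta$.
\end{theorem}

We shall need the following rank bound. By the degree of a function $\FF_2^N \to \FF_2$
we mean the degree of the unique multilinear polynomial that represents it.

\begin{lemma}[\cite{CLP}]
\label{l-CLP}
Let $a \geq 0$, and let $P \colon \FF_2^N \to \FF_2$ have degree at most $N-2a$.
Then the $2^N \times 2^N$ matrix $(P(g-h))_{g,h}$ has $\FF_2$-rank at most $2^{N+1}\exp(-2a^2/N)$.
\end{lemma}

Its short proof is recalled in section \ref{s-poly}.

\begin{proof}[Proof of theorem \ref{th-main}]
Choose an $\FF_2$-basis and identify $V$ with $\FF_2^N$. Since $F$ has dimension $20j$ over $\FF_2$,
\begin{equation}
N = 120\, j\, m(5r) \leq 120\, j\, (6r)^v \leq r^{v+1}.
\label{eq-N}
\end{equation}
Define $P \colon V \to \FF_2$ by
\begin{equation*}
P(g) = \sum_{f \in W, \; f^5 = g} \binom{w(f)}{M-1} \bmod 2.
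\end{equation*}
\par
{\it The support of $P$.} Since $M$ is a power of $2$, Lucas's theorem shows that $\binom{w}{M-1}$ is odd
if and only if $w \equiv -1 \bmod M$. The only solution of $f^5 = 0$ is $f = 0$, and $w(0) = n \equiv -1 \bmod M$.
So $P(0) = 1$. Suppose that $g \neq 0$ and $P(g) \neq 0$. Then $g = f^5$ for some nonzero $f \in W$ with
$w(f) \equiv -1 \bmod M$, and \ref{p-points}(b) forces $w(f) = M-1$.
So \ref{p-lattice}(b) and \eqref{eq-dist} give the implication
\begin{equation*}
g \neq h \text{\; and \;} P(g-h) \neq 0 \quad \Longrightarrow \quad \op{dist}(c(g),c(h)) = \delta.
\end{equation*}
Hence the submatrix of $(P(g-h))$ with rows and columns indexed by $c^{-1}(A)$ is the identity matrix.
\par
{\it The degree of $P$.} For each subset $I \subseteq \lbrace 1, \dotsc, n \rbrace$ of size $M-1$, let
\begin{equation*}
W_I = \lbrace f_0 s + f_1 t \in W \colon f_0(x_i) = f_1(x_i) = 0 \text{\; for all \;} i \in I \rbrace.
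\end{equation*}
Then $\dim_F W_I \geq 9M/4 - 2(M-1) > M/4$, so $\dim_{\FF_2} W_I > 5M$.
An element $f \in W$ lies in $W_I$ for exactly $\binom{w(f)}{M-1}$ sets $I$.
So for every function $R \colon V \to \FF_2$ we have
\begin{equation}
\sum_{g \in V} P(g) R(g) = \sum_{I} \sum_{f \in W_I} R(f^5).
\label{eq-dual}
\end{equation}
The map $f \mapsto f^4$ is $\FF_2$-linear. So each of the $N$ coordinates of $f^5 = f \cdot f^4$ has degree at most $2$
as a function on the $\FF_2$-vector space $W_I$. If $R$ has degree at most $2M$, then $f \mapsto R(f^5)$ has degree
at most $4M < \dim_{\FF_2} W_I$. A function on $\FF_2^k$ of degree less than $k$ has sum zero.
Thus \eqref{eq-dual} vanishes whenever $\deg R \leq 2M$.
\par
Let $\prod_{i \in S} y_i$ be a monomial of largest degree in $P$, and take $R = \prod_{i \notin S} y_i$.
The product of $R$ with any other monomial of $P$ omits a variable, so it has sum zero.
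Hence $\sum_g P(g)R(g) = 1$. It follows that $\deg R > 2M$, that is, $\deg P < N-2M$.
\par
{\it The rank.} Apply lemma \ref{l-CLP} with $a = M$. By \eqref{eq-N} we have $M^2/N \geq r^{v-5}$. So
\begin{equation*}
\abs{A} \leq \op{rank}_{\FF_2}(P(g-h)) \leq 2\exp(-2r^{v-5})\, 2^N \leq \exp(-r^{v-5})\, \abs{C}.
\end{equation*}
This bound fails for $A = C$. So the distance $\delta$ does occur in $C$, and by \ref{t-code} it is the minimum distance.
\end{proof}

\begin{corollary}
\label{c-main}
Let $\epsilon > 0$, and let $d$ be sufficiently large in terms of $\epsilon$.
There is a binary linear code $C \subseteq \lbrace 0,1 \rbrace^d \subseteq \RR^d$ such that every independent set of
its contact graph has at most $\exp(-d^{1/3-\epsilon})\abs{C}$ elements.
This graph is the same for all the norms $\ell_p$ with $1 \leq p < \infty$,
and its chromatic number is at least $\exp(d^{1/3-\epsilon})$. In particular \eqref{eq-main} holds.
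\end{corollary}
\begin{proof}
Fix $v \geq 6$ with $(v-5)/(3v+157) > 1/3 - \epsilon$. Let $r$ be the largest odd power of $2$ such that
$r^{3v+157} \leq d$. Then $r > \tfrac{1}{4} d^{1/(3v+157)}$. So for large $d$, the standing assumption of \ref{param}
holds and $r^{v-5} \geq d^{1/3-\epsilon}$.
By \eqref{eq-dim}, the code of \ref{t-code} has length at most $d$. Extend it to length $d$ by zero coordinates.
\par
The $\ell_p$ distance between two points of $\lbrace 0,1 \rbrace^d$ is the $p$-th root of their Hamming distance.
So the edges of the contact graph are the pairs of words at Hamming distance $\delta$, and theorem \ref{th-main}
bounds its independent sets. Each class of a proper coloring is an independent set, which gives the bound on the chromatic number.
\end{proof}

\begin{remark}
Real eigenvalues do not detect the large chromatic number. The contact graph is the Cayley graph of $V$ with connection set
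$\Sigma = \lbrace g \colon \beta(g) = -b \rbrace$. Since $\beta$ is a sum of $D$ characters, one of them has average at most
$-b/D$ on $\Sigma$. So the least eigenvalue $\lambda_{\min}$ of the graph is at most $-\abs{\Sigma}\, b/D$.
Hoffman's lower bound for the chromatic number is therefore only
\begin{equation*}
1 - \abs{\Sigma}/\lambda_{\min} \leq 1 + D/b \leq 2q.
\end{equation*}
This is why we turn to the rank in characteristic $2$.
\end{remark}

\section{Polynomials over finite fields}
\label{s-poly}

\begin{topic}
Here we prove proposition \ref{p-points} and lemma \ref{l-CLP}. The tools are standard.
We use the Schwartz--Zippel bound: a nonzero polynomial of degree at most $a$ in $k$ variables over $F$
has at most $aQ^{k-1}$ zeros in $F^k$. We also use the following consequence of the union bound.
If each of $n$ independent events has probability at most $p$, then the probability that at least $K$ of them occur is at most
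\begin{equation}
\binom{n}{K} p^K \leq (3np/K)^K.
\label{eq-tail}
\end{equation}
Call a nonzero element $f_0 s + f_1 t$ of $V_1$ {\it primitive} if $f_0$ and $f_1$ have no nonconstant common factor in $F[X]$.
\end{topic}

\begin{lemma}
\label{l-coprime}
If $f_0 s + f_1 t \in V_1$ is primitive, then $f_0$ and $f_1$ have at most $r^3 Q^{v-2}$ common zeros in $F^v$.
\end{lemma}
\begin{proof}
If one of the two polynomials is constant, then by primitivity one of them is a nonzero constant, and there are no common zeros.
So assume that both are nonconstant. Since $r < Q$, the top homogeneous part of $f_0$ is nonzero at some point of $F^v$.
After a linear change of variables and a scaling, we may therefore assume that $f_0$ is monic of positive degree in $X_v$.
By Gauss's lemma, the resultant of $f_0$ and $f_1$ with respect to $X_v$ is a nonzero polynomial in $X_1, \dotsc, X_{v-1}$.
It has degree at most $r^2$ and lies in the ideal $(f_0,f_1)$.
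So there are at most $r^2Q^{v-2}$ possibilities for the first $v-1$ coordinates of a common zero.
Each of them extends to at most $r$ zeros of $f_0$.
\end{proof}

\begin{lemma}
\label{l-subspace}
There is an $F$-subspace $W \subseteq V_1$ of dimension $k = 9M/4$ all of whose nonzero elements are primitive.
\end{lemma}
\begin{proof}
The space $V_1$ has dimension $2m(r)$. For $1 \leq a \leq r$, the number of nonzero pairs $(f_0,f_1)$
with a common factor of degree $a$ is at most $Q^{m(a)+2m(r-a)}$.
The exponent is a convex function of $a$, so it is at most
\begin{equation*}
\max \lbrace v+1+2m(r-1), \; m(r)+2 \rbrace.
\end{equation*}
We have $m(r) \geq m(r) - m(r-1) \geq r^{v-1}/(v-1)!$, whereas $k = \tfrac{9}{4} r^{v-2}$.
So for large $r$ this maximum is at most $2m(r)-k-1$.
Hence at most $rQ^{2m(r)-k-1}$ nonzero elements of $V_1$ fail to be primitive.
\par
A uniformly random subspace of dimension $k$ contains a given nonzero element with probability at most $Q^{k-2m(r)}$.
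So the expected number of its nonzero elements that are not primitive is at most $r/Q < 1$.
\end{proof}

\begin{proof}[Proof of proposition \ref{p-points}]
Take $W$ from lemma \ref{l-subspace}. Choose $x_1, \dotsc, x_n \in F^v$ independently and uniformly.
Recall that $n < r^{v+12}$ and $Q = r^{20}$.
\par
If (a) fails, then some nonzero polynomial of degree at most $5r$ vanishes at $x_i$ for at least $r^{v+1}$ indices $i$.
There are at most $Q^{(6r)^v}$ such polynomials. Each vanishes at a random point with probability at most $5r/Q = 5r^{-19}$.
By \eqref{eq-tail}, the probability that (a) fails is at most
\begin{equation*}
r^{20(6r)^v} \bigl(15\, r^{-8}\bigr)^{r^{v+1}}.
\end{equation*}
\par
The space $W$ has $Q^{9M/4} = r^{45M}$ elements. By lemma \ref{l-coprime}, both coefficients of a given nonzero $f \in W$
vanish at a random point with probability at most $r^3/Q^2 = r^{-37}$.
Apply \eqref{eq-tail} with $K = 2M-1 \geq r^{v-2}$. The probability that (b) fails is at most
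\begin{equation*}
r^{45M} \bigl(3\, r^{-23}\bigr)^{2M-1} \leq r^{23} (9/r)^{M}.
\end{equation*}
For fixed $v$, both bounds tend to $0$ as $r \to \infty$. So for large $r$ some choice of the points satisfies (a) and (b).
\end{proof}

\begin{proof}[Proof of lemma \ref{l-CLP}]
Expand $P(g-h)$ as a sum of multilinear monomials in the coordinates of $g$ and $h$.
Each monomial has degree at most $N/2-a$ in $g$, or has degree at most $N/2-a$ in $h$.
Group the monomials of the first kind by their factor in $g$, and the remaining ones by their factor in $h$.
Each group is a matrix of rank at most one. So the rank is at most
\begin{equation*}
2\sum_{0 \leq i \leq N/2-a} \binom{N}{i} \leq 2^{N+1}\exp(-2a^2/N),
\end{equation*}
by Hoeffding's inequality for the binomial distribution.
\end{proof}

\end{document}
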